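\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\E{{\bf E}}
\def\P{{\bf P}}
\def\Eo{{\bf E}^{\circ}}
\def\Po{{\bf P}^{\circ}}
\def\ee{\epsilon}
\def\cA{{\cal A}}
\def\cN{{\cal N}}
\def\st{\leq_{\rm st}}
\def\proof{\noindent{\bf Proof: }}
\def\cqfd{\hfill$\blacksquare$\medskip}

\begin{document}

\title{{\bf COMPARISON THEOREMS FOR THE SPEED OF BIASED RANDOM WALKS ON GALTON-WATSON TREES}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $v(\lambda,\nu)$ be the speed of the $\lambda$-biased random walk on a supercritical Galton-Watson tree with offspring variable $\nu$. Ben Arous, Fribergh and Sidoravicius asked whether, for trees without leaves, the speed increases when $\nu$ increases stochastically. We prove that it does, for every bias. For trees with leaves, where extra children may build deeper traps, we show that the same statement holds for all offspring laws if and only if $\lambda\geq1$. We also prove that, for every offspring law, the speed is strictly decreasing in $\lambda$ from $1+\sqrt2$ up to the recurrence threshold. No smaller constant has this property.

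\medskip
\noindent{\it MSC 2020 subject classifications:} 60K37, 60J80, 60E15.

\medskip
\noindent{\it Key words and phrases:} biased random walk, effective conductance, Galton-Watson tree, percolation, speed, stochastic domination.
\end{abstract}

\section{Introduction.}

A basic problem about random walks on trees is to understand how their behaviour depends on the transition probabilities and on the tree; see \cite{LPP97} for a list of such questions. Duquesne \cite{Du} lets the bias of a walk on a regular tree tend to its critical value and obtains a continuum limit for the range. His analysis starts from the fact that the height of the particle is a random walk on $\mathbb Z$. The same fact gives the speed: on the $k$-ary tree, with weight $\lambda<k$ for the parent and weight $1$ for each child, it equals $(k-\lambda)/(k+\lambda)$. This expression increases with $k$ and decreases with $\lambda$. On a random tree the height is no longer Markovian, and we ask how much of these two properties remains.

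Let $\nu$ be an offspring variable with mean $m\in(1,\infty)$, generating function $f$ and extinction probability $q$. Take a Galton-Watson tree with this offspring law and give its root a parent $\partial$, at which the walk is reflected. The {\it $\lambda$-biased walk} $(W_n;n\geq0)$ starts at the root. From a vertex with $k$ children it jumps
\begin{itemize}
\item to the parent with probability $\lambda/(\lambda+k)$;
\item to each child with probability $1/(\lambda+k)$.
\end{itemize}
On the event of survival, the walk is transient if and only if $\lambda<m$. In that case $|W_n|/n$ converges a.s.\ to a constant $v(\lambda,\nu)$, which is positive if and only if $\lambda>\lambda_c$. Here $\lambda_c=f'(q)$ if $q>0$ and $\lambda_c=0$ otherwise (see \cite{Ly,LPP96}). We set $v=0$ for $\lambda\geq m$.

Ben Arous, Fribergh and Sidoravicius \cite{BFS} asked whether stochastic domination $\nu\st\bar\nu$ implies
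\begin{equation}\label{goal}
v(\lambda,\nu)\leq v(\lambda,\bar\nu)
\end{equation}
when there are no leaves. For $\lambda=1$ this follows from the explicit formula of \cite{LPP95}. Mehrdad, Sen and Zhu \cite{MSZ} proved it for $\lambda$ below a threshold that depends on the two laws.

The dependence on $\lambda$ has also been studied mainly for trees without leaves, following a question of Lyons, Pemantle and Peres \cite{LPP96,LPP97}. There are results for small $\lambda$ \cite{BFS,Ai2,SWX}, for high offspring laws \cite{Sc}, a computer-assisted result \cite{MK}, and the Einstein relation at $\lambda=m$ \cite{BHOZ}. With leaves, the speed vanishes both for $\lambda\leq\lambda_c$ and for $\lambda\geq m$, and it is conjectured to be unimodal in between \cite{BF}.

Theorem \ref{main} answers the question of \cite{BFS} for every $\lambda$. It also shows that {\bf for arbitrary offspring laws, (\ref{goal}) always holds if and only if $\lambda\geq1$}. Theorem \ref{bias} shows that all local maxima of $\lambda\mapsto v(\lambda,\nu)$ in the ballistic range lie in $(\lambda_c,1+\sqrt2\,]$, and that this universal bound is optimal.

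Here is an outline of the argument. We start from A\"{\i}d\'ekon's formula \cite{Ai} for the speed. For $\lambda>1$, a M\"obius transform $y$ of the conductance of the tree turns it into a ratio of two quadratic expressions in the moments of $y$. Adding children increases all these moments. An exchangeability inequality shows that, without leaves, the speed increases with each moment separately, which gives (\ref{goal}). With leaves, the first moment may act in the wrong direction. One must then prove that the increase of $y$ cannot be concentrated on its small values. This is the content of Lemma \ref{key}, the main technical step.

Sections 2.1 and 2.2 contain the formulas for the speed, and the theorems are stated in Section 2.3. Section 3.1 gives the moment estimates. The two theorems are proved in Sections 3.2 and 3.3, and Lemma \ref{key} in Section 3.4.

\section{Preliminaries and definitions}

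\subsection{Backbone, conductance and speed}

Set $b=1-q$ and $\rho=q/b$. We write $\Po$ and $\Eo$ when all the trees involved are conditioned to survive. Let $K$ be the number of children of the root that have infinitely many descendants. Given $\nu$, it is binomial with parameters $\nu$ and $b$. Let $\nu^\circ$ be distributed as $K$ given $K\geq1$. Under $\Po$, the vertices with infinitely many descendants form a Galton-Watson tree with offspring variable $\nu^\circ$, called the {\it backbone}. We set
$$p=\P(\nu^\circ=1)=f'(q).$$

Let $\beta$ be the probability, given the tree, that the walk never hits $\partial$. It is an effective conductance, so it increases with the tree, decreases with $\lambda$, and depends only on the backbone. It satisfies
\begin{equation}\label{rec}
\beta=\frac S{\lambda+S},\qquad S=\beta_1+\dots+\beta_\nu,
\end{equation}
where the $\beta_i$ are copies of $\beta$, independent of each other and of $\nu$. If $\lambda<m$, then $\Po$-a.s.\ $\max(0,1-\lambda)<\beta<1$.

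\begin{proposition}\label{formula}
Let $\lambda_c<\lambda<m$, let $\beta'$ be an independent copy of $\beta$, and set $D=\lambda-(1-\beta)(1-\beta')$. With the convention $0/0=0$,
\begin{equation}\label{speed}
v(\lambda,\nu)=\frac{\E[\beta\beta'/D]}{\E[(\beta+\beta'-\beta\beta')/D]}.
\end{equation}
\end{proposition}

\proof Theorem 1.1 of \cite{Ai} states that, for $f'(q)<\lambda<m$,
$$v=\frac{\E[(\nu-\lambda)\beta_0G]}{\E[(\nu+\lambda)\beta_0G]},\qquad G=\frac1{\lambda-1+\beta_0+S},$$
where $\beta_0$ is a further independent copy of $\beta$. Take $\beta'=\beta_0$. By (\ref{rec}), $G=(1-\beta)/D$. By exchangeability, $\E[\nu\beta_0G]=\E[SG]=\lambda\E[\beta/D]$. This gives (\ref{speed}).

There remains the case where $q=0$ and $\lambda\leq\P(\nu=1)$. The formula is used in this range in \cite{SWX}; we include a justification. Fix $\lambda<1$ and the law of $\nu$ given $\nu\geq2$, and let $p=\P(\nu=1)$ vary. Since (\ref{speed}) holds for $p<\lambda$, it suffices to show that both sides are analytic in $p\in(0,1)$.

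Consider finitely many walks, independent given the tree. The annealed probability that they follow prescribed paths of total length $\ell$ is a product of at most $\ell$ factors $cp+c'(1-p)$ with $c,c'\geq0$. Given $\eta>0$, a small complex perturbation of $p$ multiplies its modulus by at most $(1+\eta)^\ell$.

Let $H$ be the hitting time of $\partial$, and let $\Gamma$ be the first positive time at which the walk reaches a new vertex whose parent it never visits again. Then $v=\E[\,|W_\Gamma|\mid H=\infty]/\E[\Gamma\mid H=\infty]$. Moreover, the conditional law of $(W_0,\dots,W_\Gamma)$ gives each possible path its annealed probability (see \cite[Section 3]{LPP96}). The increments of $|W_n|$ dominate those of a walk on $\mathbb Z$ that goes up with probability $1/(1+\lambda)>1/2$. As in \cite{BFS}, regeneration times of the latter walk are regeneration times of $W$, so $\Gamma$ has an exponential moment. Hence $v$ is analytic.

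The right side of (\ref{speed}) equals
$$\sum_{n\geq0}\lambda^{-n}(\mu_n-\mu_{n+1})^2\Big/\sum_{n\geq0}\lambda^{-n}(\mu_n^2-\mu_{n+1}^2),$$
where $\mu_n=\E[(1-\beta)^n]$ is the annealed probability that $n$ walks all hit $\partial$. Take $r\in(\lambda,\sqrt\lambda)$. For small $\eta$, the process $(1+\eta)^nr^{|W_n|}$, with $|\partial|=-1$, is a supermartingale up to time $H$ on every tree without leaves. So the quenched expectation of $(1+\eta)^H{\bf1}_{\{H<\infty\}}$ is at most $r$. Thus the $\mu_n$ extend to a common complex neighbourhood of $p$ with $|\mu_n|\leq r^n$, and both series converge uniformly there. \cqfd

\subsection{The encoding by moments}

In this section $1<\lambda<m$. We set
$$z=1/\lambda,\qquad\ee=1-z,\qquad h_n=\ee z^{n-1},\qquad y=\frac S{S+\lambda-1},\qquad u=zy.$$
Sums over $n$ run over $n\geq1$ from now on. For $x,x'\in[0,1)$ put
$$\chi(x)=\frac x{1-x},\qquad x\oplus x'=1-\frac{(1-x)(1-x')}{1-xx'},$$
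so that $\chi(x\oplus x')=\chi(x)+\chi(x')$. The operation $\oplus$ is increasing, convex and $1$-Lipschitz in each variable. Since $\chi(y)=S/(\lambda-1)$ and $\chi(u)=\beta/(\lambda-1)$, equation (\ref{rec}) reads
\begin{equation}\label{recy}
y=u_1\oplus\dots\oplus u_\nu,
\end{equation}
with independent copies $u_i$ of $u$.

Let $X_n=\E[y^n]$, with $X_0=1$, and let $y'$ be an independent copy of $y$. Define
\begin{equation}\label{AN}
\cN=\sum h_nX_n^2=\E\Big[\frac{\ee yy'}{1-zyy'}\Big],\qquad
\cA=\sum h_nX_nX_{n-1}=\E\Big[\frac{\ee y}{1-zyy'}\Big].
\end{equation}
Let $Y_n=\Eo[y^n]$ and $Y=Y_1$, and define $N$ and $A$ by (\ref{AN}) with $Y_n$ in place of $X_n$. Note that $X_n=bY_n$ for $n\geq1$.

We have $\beta=\ee y/(1-zy)$ and $D=\lambda\ee(1-zyy')/((1-zy)(1-zy'))$. Hence $\lambda\E[\beta\beta'/D]=\cN$ and $\lambda\E[\beta/D]=(\cA-z\cN)/\ee$. By (\ref{speed}),
\begin{equation}\label{speedy}
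\frac1v=1+\frac2\ee\Big(\frac\cA\cN-1\Big),\qquad\frac\cA\cN=\frac{A+\rho\ee Y}N.
\end{equation}

We shall use the notation
$$M=zY,\qquad\Delta_n=Y_n-Y_{n+1},\qquad t_n=\frac{Y_n}Y,\qquad\xi_n=z^{n-1}t_n^2,\qquad\Xi=\sum\xi_n=\frac N{\ee Y^2}.$$
The moments $Y_n$ will be compared with
$$Y_n^*=\frac{1-p_*}{1-p_*z^n},\qquad\text{where}\quad p_*=\frac{1-Y}{1-M}.$$
These are the moments of a variable that equals $z^j$ with probability $(1-p_*)p_*^j$, $j\geq0$, and $Y_1^*=Y$. A star indicates a quantity computed from $(Y_n^*)$. In particular $t_2^*=1/(1+z-M)$.

\subsection{Statement of the main results}

\begin{theorem}\label{main}
Let $\nu\st\bar\nu$ have distinct laws, with means in $(1,\infty)$. Then $v(\lambda,\nu)\leq v(\lambda,\bar\nu)$, with strict inequality unless both sides vanish, in each of the following cases:
\begin{description}
\item{$(i)$} $\lambda\geq1$;
\item{$(ii)$} $0<\lambda<1$ and $\P(\nu=0)=0$, or more generally $0<\lambda<1$ and $\nu^\circ\st\bar\nu^\circ$.
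\end{description}
Conversely, for every $\lambda\in(0,1)$ there are bounded offspring variables $\nu\st\bar\nu$ such that $v(\lambda,\nu)>0=v(\lambda,\bar\nu)$.
\end{theorem}

\begin{theorem}\label{bias}
For every offspring variable $\nu$ with mean $m\in(1+\sqrt2,\infty)$, the function $v(\cdot,\nu)$ is strictly decreasing on $[1+\sqrt2,m)$. Conversely, if $1<\lambda_1<\lambda_2\leq1+\sqrt2$, there is a bounded $\nu$ such that $v(\lambda_1,\nu)<v(\lambda_2,\nu)$.
\end{theorem}

\noindent We add three comments.

{\bf (a)} Consider bond percolation with parameter $c$ on a Galton-Watson tree. The cluster of the root is a Galton-Watson tree whose offspring law increases with $c$. So for $\lambda\geq1$ the speed on an infinite cluster is strictly increasing in $c$ wherever it is positive. Chen and Zhang \cite{CZ} obtained monotonicity for $\lambda=1$ under an assumption on the offspring law. On regular trees and on Poisson trees the conclusion holds for {\it every} $\lambda>0$. Indeed $\nu^\circ$ is then a binomial or Poisson variable conditioned to be positive, which increases with $c$ in the likelihood ratio order, so $(ii)$ applies.

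{\bf (b)} Theorem \ref{bias} gives the largest decreasing branch, in the picture conjectured in \cite{BF}, that is common to all offspring laws. We do not prove unimodality on $(\lambda_c,1+\sqrt2)$.

{\bf (c)} The symmetry between the $\nu+1$ branches at a vertex, which underlies Lemma \ref{sym}, was used for the speed in \cite{Ai,Ai2,SWX}. Two-tree kernels like the one in (\ref{speed}) also appear in Lin's study of harmonic measure \cite{Lin}.

\section{Proofs of the main results}

\subsection{Moment estimates}

Throughout this section $1<\lambda<m$.

\begin{lemma}\label{sym}
Let $a>0$ and $g$ be bounded measurable functions on $(0,1)$, with $g$ nondecreasing. Set $\hat a=a\circ\chi^{-1}$. Assume that for every $s>0$ the function $x\mapsto\hat a(x)\hat a(s-x)/x$ is nonincreasing on $(0,s/2]$. Then
$$\frac{\Eo[a(y)g(y)]}{\Eo[a(y)]}\geq\frac{\Eo[a(u)g(u)]}{\Eo[a(u)]}.$$
The assumption holds for $a(x)=1-x^n$, $n\geq1$, and for $a(x)=x(1-x)$.
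\end{lemma}

\proof Set $\hat g=g\circ\chi^{-1}$, and let $x_0,x_1,\dots$ be independent copies of $\chi(u)$ under $\Po$. Given $K=k\geq1$, the variable $\chi(y)$ is distributed as $t=x_1+\dots+x_k$. Put $s=x_0+t$ and
$$\psi(x)=\hat a(x)\hat a(s-x)\big(\hat g(s-x)-\hat g(x)\big).$$
It suffices to show that $\psi(x_0)$ has nonnegative expectation for each $k$. By exchangeability, this follows from the pointwise inequality $\sum_{i=0}^k\psi(x_i)\geq0$.

On $(0,s/2]$ the function $\psi(x)/x$ is nonnegative and nonincreasing. So the inequality is clear if all the $x_i$ are at most $s/2$. Otherwise we may suppose that $x_0>s/2$. Then $t<s/2$ and
$$\sum_{i=1}^k\psi(x_i)\geq\sum_{i=1}^k\frac{x_i}t\,\psi(t)=\psi(t)=-\psi(x_0).$$

If $a(x)=1-x^n$, then $\hat a(x)$ decreases and $x\hat a(x)$ increases. Since $x(s-x)$ increases on $(0,s/2]$, the assumption holds. If $a(x)=x(1-x)$, the function in question is $(s-x)/((1+x)(1+s-x))^2$, which decreases on $(0,s/2]$. \cqfd

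\begin{proposition}\label{mom}
\begin{description}
\item{$(i)$} The sequence $(Y_n/Y_n^*;n\geq1)$ is nonincreasing.
\item{$(ii)$} $\displaystyle\frac{2A}N\geq1+\frac1Y$ \ and \ $\displaystyle\Xi\leq\Xi^*\leq\frac2{(1+Y)(1-M)}$.
\item{$(iii)$} $\displaystyle\frac{\Eo[u(1-u)^2]}{\Eo[(1-u)^2]}\geq\frac M{3-2M}$.
\item{$(iv)$} $\Delta_2\geq zt_3\Delta_1$.
\item{$(v)$} Set $e_n=(1-pz)/(1-pz^n)$. Then $(t_n/e_n;n\geq1)$ is nonincreasing, and $p\leq p_*$.
\end{description}
\end{proposition}

\proof $(i)$ Apply Lemma \ref{sym} with $a(x)=1-x^n$ and $g(x)=(1-x^{n+1})/(1-x^n)$. It shows that $P_n=(1-Y_n)/(1-z^nY_n)$ is nondecreasing in $n$. Now $P_1=p_*$ and
$$\frac{Y_n^*}{Y_n}=\frac{1+\chi(P_n)(1-z^n)}{1+\chi(P_1)(1-z^n)},$$
which is therefore nondecreasing.

$(ii)$ By $(i)$, $Y_n\leq Y_n^*$. Since $h_nY_n^*Y_{n-1}^*=(1-p_*)(z^{n-1}Y_{n-1}^*-z^nY_n^*)$, we get
$$A\leq A^*=1-p_*=\frac{\ee Y}{1-M}.$$
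The function $(1-y)(1-y')/(1-zyy')$ is concave in each variable. Hence
\begin{align*}
2A-(1+z)N&=\ee\Big(1-\Eo\Big[\frac{(1-y)(1-y')}{1-zyy'}\Big]\Big)\\
&\geq\ee\Big(1-\frac{(1-Y)^2}{1-zY^2}\Big)\geq\frac{2\ee Y}{1+Y}\geq\frac{2(1-M)}{1+Y}\,A.
\end{align*}
This is the inequality $N\leq2YA/(1+Y)$. The same computation applies to the moment sequence $(Y_n^*)$, and $N^*\leq2YA^*/(1+Y)$ is the bound on $\Xi^*$.

$(iii)$ Put $U=1-u$ and $V=1-y$. Lemma \ref{sym} with $a(x)=1-x$ and $g(x)=-(1-x)^2$ gives
$$\frac{\Eo[U^3-V^3]}{\Eo[U^3]}\geq\frac{\Eo[U-V]}{\Eo[U]}.$$
We have $U-V=(\lambda-1)u$ and $U^3-V^3\leq3U^2(U-V)$. So $\Eo[uU^2]/\Eo[U^3]\geq\chi(M)/3$, which is equivalent to $(iii)$.

$(iv)$ Lemma \ref{sym} with $a(x)=x(1-x)$ and $g(x)=x$ gives
$$\Delta_2(\ee Y+z\Delta_1)\geq z\Delta_1(\Delta_2+\ee Y_3).$$

$(v)$ By (\ref{recy}), $(1-pz^n)Y_n=\Eo[y^n;K\geq2]$. The right side is nonincreasing in $n$. It is also at most $1-p$, and for $n=1$ this is the inequality $p\leq p_*$. \cqfd

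For a bounded sequence $\delta=(\delta_n;n\geq1)$ we set
$$L(\delta)=2\sum z^{n-1}t_n\delta_n-\Xi\,\delta_1.$$

\begin{proposition}\label{comp}
Let $\bar y$ be a $[0,1]$-valued variable such that $\delta_n=\E[\bar y^n]-\E[y^n]\geq0$ for all $n\geq1$. Define $\bar\cA$ and $\bar\cN$ from $\bar y$ by (\ref{AN}). Then
$$\frac\cA\cN\,\bar\cN-\bar\cA\ \geq\ b\ee\Big(\ee Y\delta_1+\rho\,\frac{L(\delta)}\Xi\Big).$$
\end{proposition}

\proof Put $R=\cA/\cN\geq1$ and expand $R\bar\cN-\bar\cA$ in $\delta$. The constant term is zero. The quadratic term is $R\sum h_n\delta_n^2-\sum_{n\geq2}h_n\delta_n\delta_{n-1}$, which is nonnegative because $(h_n)$ decreases. The linear term is $\sum h_n(2RX_n-X_{n-1}-zX_{n+1})\delta_n$. By (\ref{speedy}) and $X_0=b(1+\rho)$, it equals
$$b\sum h_n\Big(\frac{2A}NY_n-Y_{n-1}-zY_{n+1}\Big)\delta_n+b\rho\ee\,\frac{L(\delta)}\Xi.$$
Since $Y_n\geq YY_{n-1}$, Proposition \ref{mom} $(ii)$ shows that each bracket is at least $Y_n-zY_{n+1}\geq\ee Y_n$. We keep only the term $n=1$. \cqfd

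\subsection{Proof of Theorem \ref{main}}

We may assume that $\lambda_c<\lambda<m$, since otherwise $v(\lambda,\nu)=0$. A bar indicates a quantity attached to $\bar\nu$. We couple the two trees so that the second contains the first. Then $\beta\leq\bar\beta$, with strict inequality with positive probability.

\medskip
\noindent{\bf The case $\lambda>1$.} Here $\delta_n=\E[\bar y^n-y^n]>0$. If there are no leaves, then $\rho=0$, and the result follows at once from Proposition \ref{comp} and (\ref{speedy}).

In general we interpolate. For $\alpha\in[0,1]$, let $\nu_\alpha$ equal $\bar\nu$ with probability $\alpha$ and $\nu$ otherwise. The following lemma is proved in Section 3.4.

\begin{lemma}\label{key}
There is a constant $C$, depending only on $\lambda$ and on the laws of $\nu$ and $\bar\nu$, with the following property. Let $0\leq\alpha<\alpha+d\leq1$. Let $y$ and $L$ be associated with $\nu_\alpha$, let $\bar y$ be associated with $\nu_{\alpha+d}$, and set $\delta_n=\E[\bar y^n-y^n]$. Then $L(\delta)\geq-Cd\,\delta_1$.
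\end{lemma}

Along the interpolation, $\rho$ is bounded, $\Xi\geq1$, and $Y\geq\E[y]$ is bounded away from zero. So the lower bound in Proposition \ref{comp} is positive for all small $d$, uniformly in $\alpha$. By (\ref{speedy}), $v(\lambda,\nu_\alpha)<v(\lambda,\nu_{\alpha+d})$. Finitely many such steps lead from $\nu$ to $\bar\nu$.

\medskip
\noindent{\bf The case $\lambda\leq1$.} Separate the expectations in (\ref{speed}) according to which of the two trees survive. This gives
\begin{equation}\label{low}
\frac1v=\frac{1+(1-\lambda)\Eo[1/D]+2\rho\,\Eo[\beta/(\beta-1+\lambda)]}{\Eo[\beta\beta'/D]}.
\end{equation}

Let $\lambda=1$. The denominator in (\ref{low}) is then $v(1,\nu^\circ)$, which equals $\E[(\nu^\circ-1)/(\nu^\circ+1)]$ by \cite{LPP95}. Hence
$$v(1,\nu)=\frac1{1+q}\,\E\Big[\frac{(K-1)_+}{K+1}\Big].$$
We have $K\st\bar K$ and $\bar q\leq q$. If $q>0$, then $\bar q<q$. If $q=0$, then $K=\nu$ and $\bar K=\bar\nu$. In both cases the speed increases strictly.

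Let $\lambda<1$ and $\nu^\circ\st\bar\nu^\circ$. Then $\bar\lambda_c\leq\lambda_c$, so (\ref{low}) applies to both laws. On $(1-\lambda,1)^2$, the function $1/D$ decreases strictly in each variable, and $\beta/(\beta-1+\lambda)$ decreases. The function $\beta\beta'/D$ increases, since its derivative in $\beta$ is $\beta'(\beta'-1+\lambda)/D^2$. Also $\bar\rho\leq\rho$. Coupling the backbones gives (\ref{goal}). Equality would force $\bar q=q$ and equal backbone laws, and these data determine the offspring law.

\medskip
\noindent{\bf The converse.} Fix $\lambda<a<1$. Consider the offspring variable that equals $1$ with probability $a$ and $k$ otherwise, and keep each child with probability $c\in(0,1)$. For the resulting law,
$$\lambda_c=ac+(1-a)kc(1-cb)^{k-1}.$$
For fixed $c$ we have $b\geq(1-a)/2$ when $k$ is large, so $\lambda_c\to ac$ as $k\to\infty$. Thus, for large $k$, the speed is positive when $c=\lambda$. It is zero when $\lambda/a<c<1$. \cqfd

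\subsection{Proof of Theorem \ref{bias}}

Write $S_\lambda$ for the variable $S$ at bias $\lambda$. For any variable $S\geq0$ with $\P(S>0)=b$, let $F(\lambda,S)$ be the expression for $1/v$ in (\ref{speedy}), computed from $y=S/(S+\lambda-1)$. Here $\Po$ means conditioning on $S>0$. Thus $F(\lambda,S_\lambda)=1/v(\lambda,\nu)$, and
\begin{equation}\label{F}
F=1+2\Big(\frac{A-N}{\ee Y}+\rho\Big)\frac YN.
\end{equation}
Let $1+\sqrt2\leq\lambda_1<\lambda_2<m$. At bias $\lambda_2$ we have $\Xi\leq1/\ee\leq2$, so $L(\delta)\geq0$ for every nonnegative $\delta$. Since $S_{\lambda_1}\geq S_{\lambda_2}$, Proposition \ref{comp} gives
\begin{equation}\label{freeze}
F(\lambda_2,S_{\lambda_2})\geq F(\lambda_2,S_{\lambda_1}).
\end{equation}

\noindent{\bf Claim:} the derivative of $\lambda\mapsto F(\lambda,S_{\lambda_1})$ at $\lambda_1$ is positive.

\medskip
The second derivative of this function is bounded when $\lambda$ and $\lambda_1$ stay in a compact subset of $(1,m)$, because $N\geq\ee Y^2$ is then bounded below. So the Claim and (\ref{freeze}) give $1/v(\lambda_2,\nu)\geq1/v(\lambda_1,\nu)-O((\lambda_2-\lambda_1)^2)$. Summing over fine partitions shows that $1/v$ is nondecreasing. They also show that $1/v$ is constant on no interval. The first part of the theorem follows.

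\medskip
\noindent{\bf Proof of the Claim:} Keep $S=S_{\lambda_1}$ fixed and let $S'$ be an independent copy. We have $(A-N)/\ee=\Eo[y\pi]$, where
$$\pi=\frac{1-y'}{1-zyy'}=\Big(1+\frac{S'}\lambda\Big(1+\frac1{S+\lambda-1}\Big)\Big)^{-1}.$$
This quantity increases with $\lambda$ and with $S$. The law of $S$ biased by $y=S/(S+\lambda-1)$ increases with $\lambda$ in the likelihood ratio order. Hence $(A-N)/(\ee Y)$ is nondecreasing in $\lambda$. By (\ref{F}), it remains to show that $N/Y$ has a positive derivative in $z$ at $z=1/\lambda_1$.

Let a dot denote $z\ee\,\partial/\partial z$. Then $\dot y=y(1-y)$, so $\dot Y_n=n\Delta_n$. Moreover $\dot h_n=z((n-1)h_{n-1}-nh_n)$. Summation by parts gives
$$\dot N=\sum nh_n\Delta_n(2\ee Y_n+z\Delta_n).$$
The sequence $(\Delta_n)$ is log-convex, so $\Delta_n/\Delta_1\geq(zt_3)^{n-1}$ by Proposition \ref{mom} $(iv)$. Set $c_n=2\ee nz^{n-1}$. Dropping the positive terms $znh_n\Delta_n^2$ for $n\geq2$, we obtain
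\begin{equation}\label{der}
\frac{Y\dot N-N\dot Y}{\ee Y^2\Delta_1}>z(1-t_2)+\sum z^{n-1}t_n\big(c_nt_3^{n-1}-t_n\big).
\end{equation}

We show that the right side is at least $\sum z^{n-1}(c_n-1)$. The term $n=1$ equals $c_1-1$. For $n=2$, use $t_3\geq t_2^2$ and $c_2=4\ee z\leq1$:
$$1-t_2+t_2(c_2t_3-t_2)-(c_2-1)\geq(1-t_2)+(1-t_2^2)-(1-t_2^3)\geq0.$$
For $n\geq3$ and $z\leq\sqrt2-1$, we have $\ee n^2z^{n-1}\leq9\ee z^2<1$, that is, $c_n\leq2/n$. Since $t_n\leq t_3$ and $1-t^2\geq\frac2n(1-t^n)$ on $[0,1]$,
$$t_n\big(c_nt_3^{n-1}-t_n\big)\geq c_nt_n^n-t_n^2\geq c_n-1.$$
Therefore the right side of (\ref{der}) is at least
$$\sum z^{n-1}(c_n-1)=\frac{2\ee}{(1-z^2)^2}-\frac1\ee=\frac{2-(1+z)^2}{\ee(1+z)^2}\geq0.$$
This proves the Claim.

\medskip
\noindent{\bf The converse.} Let $\nu$ take the values $1$, $k$ and $0$ with probabilities $a$, $c$ and $1-a-c$. Fix $\lambda>1$ and let $k\to\infty$. The mean of $\beta$ is nondecreasing in $k$ and eventually positive. So, given $\nu=k$, we have $y\to1$ in probability. By (\ref{recy}), $X_n\to c/(1-az^n)$ for $n\geq1$. Formula (\ref{speedy}) then yields
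$$\lim_{c\to0}\lim_{k\to\infty}\frac{2v(\lambda,\nu)}c=(1-az)\sum\frac{h_n}{(1-az^n)^2}=1+a\Big(\frac2{\lambda+1}-\frac1\lambda\Big)+O(a^2).$$
The coefficient of $a$ is strictly increasing on $[1,1+\sqrt2\,]$. It remains to choose $a$ small, then $c$ small, then $k$ large. \cqfd

\subsection{Proof of Lemma \ref{key}}

We now write $\nu\leq\bar\nu$ for the coupled variables $\nu_\alpha$ and $\nu_{\alpha+d}$. All constants in $O(\cdot)$ are uniform in $\alpha$, $d$ and $n$. Since $L(\delta)\geq-\delta_1/\ee$, we may assume that $d$ is small.

If $M\leq\ee$, then $(1+Y)(1-M)=1+Y(\ee-M)\geq1$. So $\Xi\leq2$ by Proposition \ref{mom} $(ii)$, and $L(\delta)\geq0$. From now on we assume that $M>\ee$, that is, $z>1-M$. Since $p\leq p_*$, this implies
\begin{equation}\label{half}
ze_2\geq zt_2^*=\frac z{z+1-M}\geq\frac12,\qquad\xi_2^*=\frac z{(z+1-M)^2}\geq\frac1{(2-M)^2}.
\end{equation}
By convexity, $\bar q\geq f(\bar q)-d\geq q+p(\bar q-q)-d$. As $1-p\geq1-p_*\geq\ee Y$, we get $q-\bar q=O(d)$. Consequently $\bar M=z\E[\bar y]/\bar b\geq M-O(d)$.

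\medskip
\noindent{\bf Step 1: decomposition of $\delta$.} With a random pair $V\leq\bar V$ in $[0,1)$ we associate the measure $\kappa(dx)=\P(V<x<\bar V)\,dx$. We write
$$\kappa_n=\int nx^{n-1}\kappa(dx)=\E[\bar V^n-V^n].$$
The barycentre of $\kappa$ is $\kappa_2/(2\kappa_1)$. If $B$ is independent of the pair, the measure $\kappa^B$ associated with $(B\oplus V,B\oplus\bar V)$ is given by
\begin{equation}\label{shift}
\int g\,d\kappa^B=\E\int g(B\oplus x)\,\frac{(1-B)^2}{(1-Bx)^2}\,\kappa(dx).
\end{equation}

Let $(u_i,\bar u_i)$ be independent copies of the coupled pair $(u,\bar u)$, independent of $(\nu,\bar\nu)$. We pass from $y=u_1\oplus\dots\oplus u_\nu$ to $\bar y=\bar u_1\oplus\dots\oplus\bar u_{\bar\nu}$ one term at a time.
\begin{itemize}
\item First we add the terms $u_i$, $\nu<i\leq\bar\nu$. The pair $(0,u_i)$ has $\kappa_n=bMz^{n-1}t_n$. Its barycentre is $zt_2/2\geq M/2$.
\item Then we replace $u_i$ by $\bar u_i$, for $i=1,\dots,\bar\nu$ in this order. The pair $(u_i,\bar u_i)$ has $\kappa_n=z^n\delta_n$. Its barycentre is $r:=z\delta_2/(2\delta_1)$.
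\end{itemize}
At each move, the $\oplus$-sum $B$ of the other terms is independent of the pair concerned. We separate the contributions of the events $B=0$ and $B>0$:
$$\delta_n=\sigma z^{n-1}t_n+\tilde pz^n\delta_n+\varphi_n.$$
Here $\sigma\geq0$, the measure $\varphi$ collects all contributions with $B>0$, and $\tilde p=\E\sum_{i\leq\bar\nu}\bar q^{\,i-1}q^{\bar\nu-i}$. The number $\tilde p$ lies between $\bar f'(\bar q)$ and $\bar f'(q)$. Since $q$ stays away from $1$, it follows that $\tilde p=p+O(d)$. As $\delta_n\leq n\delta_1$, we obtain
\begin{equation}\label{dec}
(1-pz)\delta_n=e_n\big(\sigma z^{n-1}t_n+\varphi_n\big)+O(nd\delta_1).
\end{equation}

\medskip
\noindent{\bf Step 2: the barycentre of $\varphi$.} Put $\omega=M/(3-2M)$. Let $\kappa$ have barycentre $s$, and let $B=u\oplus c$, where $u$ has its law under $\Po$ and $c\in[0,1)$ is a constant. We claim that $\kappa^B$ has barycentre at least $\omega\oplus s$.

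We have $\kappa^B=(\kappa^c)^u$. The weight in (\ref{shift}) increases with $x$, and $c\oplus x\geq x$. So $\kappa^c$ has barycentre at least $s$, and we may assume that $c=0$. Now take $u$ and $x$ independent, with $u$ biased by $(1-u)^2$ and with $x$ distributed as $\kappa/\kappa_1$. The barycentre of $\kappa^B$ is the average of $u\oplus x$ with the weight $(1-ux)^{-2}$. Both functions increase in both variables. By the Harris inequality, this average is at least the unweighted one. By Jensen's inequality in each variable and Proposition \ref{mom} $(iii)$, the latter is at least $\omega\oplus s$. This proves the claim.

In a move with $B>0$, condition on $(\nu,\bar\nu)$, on the position of the first nonzero term of $B$, and on the other terms of $B$. That first term is then distributed as $u$ or as $\bar u$, conditioned to be positive. So the claim applies, with an error $O(d)$ in the second case because $\bar M\geq M-O(d)$.

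Set $w=\omega\oplus(M/4)$ and $\theta=\chi(M)$. Then
\begin{equation}\label{w}
\chi(w)=\frac\theta3+\frac\theta{4+3\theta}\geq\frac\theta{2+\theta}=\chi(M/2),
\end{equation}
so $w\geq M/2$. Let $\eta=(M/4-r)_+$. Both kinds of pairs in Step 1 have barycentre at least $M/4-\eta$. Hence
$$\varphi_2/2\geq\big(w-\eta-O(d)\big)\varphi_1.$$
On the other hand, (\ref{dec}) for $n=1,2$ and (\ref{half}) give
$$r=ze_2\,\frac{\sigma zt_2+\varphi_2}{2(\sigma+\varphi_1)}+O(d)\geq\frac M4-\frac\eta2-O(d).$$
Therefore $\eta=O(d)$. By Jensen's inequality,
\begin{equation}\label{phi}
\varphi_n\geq n\big(w^{n-1}-O(nd)\big)\varphi_1.
\end{equation}

\medskip
\noindent{\bf Step 3: conclusion.} Set $g_n=z^{n-1}e_n$. We insert (\ref{dec}) in the definition of $L$, and use $e_n\geq t_n$, (\ref{phi}) and $\varphi_1\leq\delta_1$. This gives
$$(1-pz)L(\delta)\geq\sigma\sum\xi_n(2g_n-1)+\varphi_1\sum\xi_n(2nw^{n-1}-1)-O(d\delta_1).$$
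It remains to show that both sums are nonnegative.

For the first one, note that $g_n$ decreases from $1$ to $0$ and that $g_n-g_{n+1}$ is proportional to $z^{n-1}e_ne_{n+1}$. So $\xi_n/(g_n-g_{n+1})$ is proportional to $(t_n/e_n)^2\,e_n/e_{n+1}$, which is nonincreasing by Proposition \ref{mom} $(v)$. Chebyshev's sum inequality, with weights $g_n-g_{n+1}$, gives
$$\frac1\Xi\sum\xi_ng_n\geq\sum(g_n-g_{n+1})g_n\geq\frac12\sum(g_n^2-g_{n+1}^2)=\frac12.$$

For the second sum, note that $(nw^{n-1})$ is log-concave and starts at $1$. So $2nw^{n-1}-1$ changes sign once, from positive to negative. Since $\xi_n/\xi_n^*$ is nonincreasing by Proposition \ref{mom} $(i)$, it suffices to treat $\xi_n^*$ in place of $\xi_n$. By log-convexity, $\xi_n^*\geq(\xi_2^*)^{n-1}$. Using (\ref{half}) and Proposition \ref{mom} $(ii)$, we get
$$\sum\xi_n^*\,nw^{n-1}\geq\Big(1-\frac w{(2-M)^2}\Big)^{-2},\qquad\frac{\Xi^*}2\leq\frac1{1-M^2}.$$
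As $1-M^2=(1+2\theta)/(1+\theta)^2$, we only need to check that
\begin{equation}\label{last}
(1+\theta)\Big(1-\frac w{(2-M)^2}\Big)\leq\sqrt{1+2\theta}.
\end{equation}
By (\ref{w}), $w=\theta(7+3\theta)/(12+16\theta+3\theta^2)$. Also $2-M=(2+\theta)/(1+\theta)$. So the left side of (\ref{last}) equals $1+\theta Q_1/Q_2$, where
$$Q_1=41+88\theta+58\theta^2+12\theta^3,\qquad Q_2=48+112\theta+88\theta^2+28\theta^3+3\theta^4.$$
We have $8Q_2-(9+2\theta)Q_1=15+22\theta+6\theta^2>0$ and $4\sqrt{1+2\theta}\leq5+2\theta$. Hence
$$\frac{\theta Q_1}{Q_2}\leq\frac{8\theta}{9+2\theta}\leq\frac{2\theta}{1+\sqrt{1+2\theta}}=\sqrt{1+2\theta}-1.$$
This is (\ref{last}), and the lemma is proved. \cqfd

\end{document}
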